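# Dualizability of finite algebras is undecidable, and is $\Pi^1_1$-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a finite algebra admits a natural duality. In fact dualizability is $\Pi^1_1$-complete, even in one fixed finite signature, so it has no arithmetical characterization. Dualizability by a finite set of relations is $\Sigma^0_2$-complete. We also construct a finite algebra of finite signature that is dualizable, but not by any finite set of relations.

## 1. Introduction

An object carrying two compatible structures induces a dual adjunction, which restricts to a dual equivalence between the reflexive objects. Lucyshyn-Wright [1] develops this correspondence for enriched algebraic theories and characterizes when the basic free objects are reflexive. To obtain a duality theorem like those of Stone, Priestley and Pontryagin, one needs *all* the algebras to be reflexive. For finite dualizing objects, this is the subject of natural duality theory [2, 3].

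Let $M$ be a finite algebra, and let $\mathsf{ISP}(M)$ be the quasivariety of algebras embeddable in powers of $M$. All algebras are nonempty. Give $D(A)=\operatorname{Hom}(A,M)\subseteq M^A$ the product topology. An *evaluation* is a map $D(A)\to M$ of the form $h\mapsto h(a)$ with $a\in A$.

A *compatible relation* is a subalgebra of a finite power of $M$. Such relations are interpreted pointwise on $D(A)$. A set of compatible relations *dualizes* $M$ if, for every $A\in\mathsf{ISP}(M)$, every continuous map $D(A)\to M$ preserving them is an evaluation. One may also allow compatible total and partial operations, but these can be replaced by their graphs. The algebra $M$ is

- *dualizable* if some set of compatible relations dualizes it;
- *$k$-dualizable* if the set of all $k$-ary compatible relations dualizes it;
- *finitely dualizable* if some finite set dualizes it, or equivalently if it is $k$-dualizable for some finite $k$.

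The central problem of the theory is to determine which finite algebras are dualizable. In particular, is there an algorithm that decides this from the operation tables?

### Previous results

An algebra with a near-unanimity term is dualizable [3], and the converse holds in congruence-distributive varieties [4]. By Maróti's theorem [5], dualizability is therefore decidable in the congruence-distributive case. In the congruence-modular case, Moore [6] gave a necessary condition and Kearnes and Szendrei [7] a sufficient one. See [8] for other classes.

The compactness theorem of Zádori and Willard [9, 10] reduces $k$-dualizability to the finite members of $\mathsf{ISP}(M)$. Pitkethly proved that dualizable unary algebras are finitely dualizable [11]. She also constructed uncountably many clones of dualizable algebras on a three-element set, so some dualizable algebras are not finitely dualizable [12]. That counting argument does not give an example of finite signature.

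McKenzie proved that finite basedness is undecidable [13], and Moore proved that finite relatedness is undecidable [14]. Moore also announced that finite dualizability is undecidable for *partial* algebras [15]. To my knowledge, the decidability of both dualizability and finite dualizability has remained open for ordinary algebras.

### New results

**Theorem A.** *Consider finite algebras of finite signature, given by their operation tables. Completeness refers to many-one reductions.*

1. *Dualizability is $\Pi^1_1$-complete. In particular, it is undecidable.*
2. *Finite dualizability is $\Sigma^0_2$-complete.*
3. *For each $k\ge5$, $k$-dualizability is $\Pi^0_1$-complete. Moreover, no decidable set contains all $5$-dualizable algebras and no non-dualizable algebra.*
4. *Some finite algebra of finite signature is dualizable but not finitely dualizable.*

*All four statements hold in the fixed signature with seven unary operations, one binary operation and one $6$-ary operation.*

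Part 1 rules out every characterization of dualizability that is built from decidable conditions by quantifying over finite objects such as terms, finite algebras and finitary relations. This holds however many quantifier alternations are allowed.

One construction gives all four parts. In Section 3 we define *machines* $T$, which are clocked cellular automata, and their languages $Z(T)$.

**Theorem B.** *From a machine $T$ one can compute a finite algebra $M_T$, in the signature above, with these properties.*

1. *$M_T$ is dualizable if and only if $Z(T)$ contains no infinite chain in the prefix order.*
2. *$M_T$ is finitely dualizable if and only if $Z(T)$ is finite.*
3. *If $Z(T)$ is empty, then $M_T$ is $5$-dualizable.*

The idea is to make homomorphisms the edges of a graph on a Stone space, in such a way that the relevant evaluations are the coboundaries modulo $2$. Duality then asks whether each continuous edge weighting that sums to zero around all cycles is a continuous coboundary. We arrange that long chordless cycles can come only from accepting computations. An infinite prefix chain of accepted words produces the graph $u\to u+1$ on the $3$-adic integers, which has no cycles but has no continuous proper $2$-colouring.

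We make no claim about full or strong dualizability, or about the congruence-modular case.

## 2. Local evaluations and upper bounds

A map $\alpha:D(A)\to M$ is *$k$-local* if it agrees with an evaluation on each set of at most $k$ points. It is *local*, or *$\infty$-local*, if it is $k$-local for all finite $k$.

A map is $k$-local exactly when it preserves all $k$-ary compatible relations [2, 10.5.1]. Indeed, for $h_1,\dots,h_k\in D(A)$, the set $\{(h_1(a),\dots,h_k(a)):a\in A\}$ is the least compatible relation containing $(h_1,\dots,h_k)$ pointwise. We write "$\infty$-dualizable" for "dualizable". Then, for $1\le k\le\infty$:

> $M$ is $k$-dualizable if and only if every continuous $k$-local map $D(A)\to M$, with $A\in\mathsf{ISP}(M)$, is an evaluation.

Every member of $\mathsf{ISP}(M)$ is locally finite. We use two standard compactness facts, also for many-sorted algebras.

- If $A$ is locally finite, a continuous map from $\operatorname{Hom}(A,M)$ to a finite discrete set depends only on the restriction to some finite subalgebra.
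- A directed inverse system of nonempty finite sets has a nonempty limit.

For $B\le C$ and $\beta:D(B)\to M$, define $\beta^C:D(C)\to M$ by $\beta^C(h)=\beta(h|_B)$. If $\beta^C$ is $k$-local, or is an evaluation, then the same holds for $\beta^{C'}$ whenever $C\le C'$.

**Lemma 2.1.** *Let $A$ be the union of a directed family $\mathcal C$ of finite subalgebras containing $B$, and let $k$ be finite. If $\beta^A$ is $k$-local, then some $\beta^C$ with $C\in\mathcal C$ is $k$-local. If $\beta^A$ is an evaluation, then some $\beta^C$ with $C\in\mathcal C$ is an evaluation.*

*Proof.* For each $C$, take the set of $k$-tuples in $D(C)$ on which $\beta^C$ agrees with no evaluation. These finite sets form an inverse system under restriction. An element of the limit would contradict the $k$-locality of $\beta^A$, so one of the sets is empty.

If $\beta^A$ is evaluation at $a$, apply the same argument to the sets $\{h\in D(C):\beta^C(h)\ne h(a)\}$, for $C$ containing $a$. ∎

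**Proposition 2.2.** *For finite $k$, $k$-dualizability is $\Pi^0_1$, uniformly in $k$. Finite dualizability is $\Sigma^0_2$, and dualizability is $\Pi^1_1$.*

*Proof.* For a finite algebra $C$, membership in $\mathsf{ISP}(M)$ is decidable. So are $k$-locality and being an evaluation for maps on $D(C)$.

Every continuous map $D(A)\to M$ has the form $\beta^A$ with $B$ finite. By Lemma 2.1, $k$-dualizability therefore need only be tested on finite algebras, which is the theorem of [9, 10]. This gives the first two bounds.

We claim that $M$ is not dualizable if and only if there are finite algebras $B\le C_1\le C_2\le\cdots$ in $\mathsf{ISP}(M)$ and a map $\beta:D(B)\to M$ such that each $\beta^{C_k}$ is $k$-local and is not an evaluation.

Given a local map $\beta^A$ that is not an evaluation, Lemma 2.1 supplies such a chain. Conversely, the union $A$ of such a chain belongs to the quasivariety $\mathsf{ISP}(M)$. The map $\beta^A$ is continuous and local, and by Lemma 2.1 it is not an evaluation. This proves the claim, and the existence of such a chain is a $\Sigma^1_1$ condition. ∎

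## 3. Machines, clocks and colours

A *machine* $T$ consists of nonempty finite alphabets $\Delta\subseteq\Gamma$, a symbol $\mathsf{acc}\in\Gamma$, and a rule
$$f:(\Gamma\cup\{\bot\})\times\Gamma\times(\Gamma\cup\{\bot\})\to\Gamma .$$
For $w=w_0\cdots w_{n-1}\in\Gamma^n$, put $\Phi(w)_i=f(w_{i-1},w_i,w_{i+1})$, where $w_{-1}=w_n=\bot\notin\Gamma$. Define
$$Z(T)=\{z\in\Delta^+:\ \Phi^{3^{|z|}-1}(z)\text{ contains }\mathsf{acc}\}.$$
Until Section 7, fix $T$ and write $Z=Z(T)$.

A *configuration of size* $n\ge1$ is a triple $(z,t,w)\in\Delta^n\times(\mathbb Z/3^n)\times\Gamma^n$. We call $z$ its *input* and $t$ its *clock*. Define a partial map on configurations by
$$\sigma(z,t,w)=\begin{cases}(z,\,t+1,\,\Phi(w))&\text{if }t\ne-1,\\ (z,\,0,\,z)&\text{if }t=-1\text{ and }w\text{ contains }\mathsf{acc}.\end{cases}$$
In the remaining case $\sigma$ is undefined. For $z\in\Delta^n$ and $0\le t<3^n$, put $c_z(t)=(z,t,\Phi^t(z))$. We regard $c_z$ as an injective function on $\mathbb Z/3^n$.

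**Lemma 3.1.** *If $z\in Z$, then $\sigma(c_z(t))=c_z(t+1)$ for all $t$. Conversely, every periodic point of $\sigma$ has the form $c_z(t)$ with $z\in Z$, and so has least period $3^{|z|}$.*

*Proof.* The first assertion is immediate. Each step advances the clock by one, so a periodic orbit with input $z$ contains a reset, and hence contains $(z,0,z)=c_z(0)$. It then runs through $c_z(1),\dots,c_z(-1)$. Finally, $\sigma(c_z(-1))$ is defined only if $z\in Z$. ∎

Let $\Lambda=\Delta\times\{1,2\}$ be the set of *colours*. Write a clock in base three as $t=\sum_{i<n}t_i3^i$.

- If $t=0$, the configuration $(z,t,w)$ *admits* every colour.
- If $t\ne0$, it admits only the colour $(z_\nu,t_\nu)$, where $\nu$ is least with $t_\nu\ne0$.

This is a Toeplitz-type coding [16]. It forces computations with compatible colour sequences to have comparable inputs.

**Lemma 3.2.** *Let $c,c'$ be periodic configurations with inputs $z,z'$, where $|z|\le|z'|$. If $\sigma^i(c)$ and $\sigma^i(c')$ admit a common colour for every $i\ge0$, then $z$ is a prefix of $z'$.*

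*Proof.* Let $t,t'$ be the clocks. We show by induction on $\nu<|z|$ that $t\equiv t'\pmod{3^{\nu+1}}$ and $z_\nu=z'_\nu$.

By induction, or trivially if $\nu=0$, we have $t'-t\equiv e3^\nu\pmod{3^{\nu+1}}$ for some $e\in\{0,1,2\}$. Put $d=e$ if $e\ne0$, and $d=1$ otherwise. Neither $d$ nor $d+e$ is divisible by $3$.

Choose $i$ with $t+i\equiv d3^\nu\pmod{3^{\nu+1}}$. Then $\sigma^i(c)$ admits only $(z_\nu,d)$, and $\sigma^i(c')$ admits only $(z'_\nu,(d+e)\bmod 3)$. Hence $e=0$ and $z_\nu=z'_\nu$. ∎

Fix an injective code for $\Delta\times\{0,1,2\}\times\Gamma$ by binary blocks of a common length $m$. We identify a configuration of size $n$ with the binary word of length $mn$ that codes $(z_0,t_0,w_0),\dots,(z_{n-1},t_{n-1},w_{n-1})$. For $\lambda\in\Lambda$, put
$$\rho_\lambda=\{(c,\sigma(c)):\ \sigma(c)\text{ is defined and }c\text{ admits }\lambda\}.$$

A pair of binary words of equal length is a word over $\{0,1\}^2$. In this sense $\rho_\lambda$ is a regular language, effectively in $T$. Indeed, a finite automaton can:

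- decode the blocks and compare the two inputs;
- check the clock increment, using a carry;
- check the rule $f$, with a delay of one block;
- check the conditions for a reset;
- check the colour at the first nonzero clock digit.

## 4. The algebra $M_T$

### Networks

We first work with algebras that have six sorts $V,E,I,O,P,Q$. Their operations are
$$\mathrm{src},\mathrm{tgt}:E\to V,\qquad \mathrm{in}:I\to V,\qquad \mathrm{out}:O\to V,\qquad \ell:E\to P,\qquad \delta:P\to Q,$$
together with $\wedge$ and $\neg$ on $P$.

A *network* is such an algebra $A$ in which all sorts are nonempty and $A_P$ is a Boolean algebra, possibly with one element. Boolean algebras are locally finite, and the operations between distinct sorts form no cycle. So every network is the directed union of its finite subnetworks.

Throughout, $+$ on $\{0,1\}$ is addition modulo $2$.

For $\lambda\in\Lambda$, take a complete deterministic finite automaton over $\{0,1\}^2$ that accepts exactly the words of $\rho_\lambda$ and the empty word. Let $K$ be its state set, $q_0$ its initial state and $K_{\rm acc}$ its set of accepting states. For $H\subseteq K$ and a letter $x$, let $H\cdot x$ be the set of states reached from $H$ by reading $x$. The finite network $M_\lambda$ has the following sorts and operations.

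- $V$ is the power set of $K$.
- $I=\{H\in V:q_0\in H\}$ and $O=\{H\in V:H\subseteq K_{\rm acc}\}$. The maps $\mathrm{in}$ and $\mathrm{out}$ are the inclusions.
- $P$ is the Boolean algebra $\{0,1\}^2$.
- $E=\{(H,x,H')\in V\times P\times V:H\cdot x\subseteq H'\}$. The maps $\mathrm{src},\ell,\mathrm{tgt}$ are the three projections.
- $Q=\{0,1\}$, and $\delta(a,b)=a+b$.

We need one more finite network, $M_*$.

- $V=\{0,1\}$ and $E=\{0,1\}^3$. The maps $\mathrm{src},\mathrm{tgt}$ are the first two projections.
- $I=O=\{0,1\}^2$. Both $\mathrm{in}$ and $\mathrm{out}$ are the first projection.
- $P$ has one element, $Q=\{0,1\}$, and $\delta$ has value $0$.

A homomorphism $h:A\to M_*$ amounts to an arbitrary choice of subsets of
$$A_V,\quad A_E,\quad A_I,\quad A_O,\quad A_Q\setminus\delta(A_P).\tag{1}$$
In each of these five sorts, the last coordinate of $h(a)$ is $1$ exactly when $a$ lies in the chosen subset.

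### Passing to one sort

We use the standard product encoding of many-sorted algebras. For a network $A$, let $A^\flat$ have universe $A_V\times A_E\times A_I\times A_O\times A_P\times A_Q$ and the following operations.

- There is a $6$-ary operation $d$ whose value takes its $i$th coordinate from its $i$th argument.
- For each network operation $g:S_1\times\dots\times S_r\to S$, there is an $r$-ary operation. It sends $(x^1,\dots,x^r)$ to $x^1$ with its $S$-coordinate replaced by $g(x^1_{S_1},\dots,x^r_{S_r})$.

This is the signature in Theorem A.

The construction $A\mapsto A^\flat$ preserves products. A nonempty subset closed under $d$ is the product of its six projections, so the subalgebras of $A^\flat$ are exactly the $B^\flat$ for subnetworks $B\le A$. A map preserving $d$ acts coordinatewise, so $\operatorname{Hom}(A^\flat,B^\flat)=\operatorname{Hom}(A,B)$.

Put $J=\Lambda\cup\{*\}$ and define
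$$M_T=\Bigl(\prod_{j\in J}M_j\Bigr)^{\flat}.$$
This algebra is computable from $T$. Every member of $\mathsf{ISP}(M_T)$ is isomorphic to some $A^\flat$. For every network $A$ we have, as topological spaces,
$$\operatorname{Hom}(A^\flat,M_T)=\prod_{j\in J}\operatorname{Hom}(A,M_j).\tag{2}$$

Let $X(A)$ be the topological *disjoint union* of the spaces $\operatorname{Hom}(A,M_j)$. A *section of sort $S$* on $A$ is a function $\alpha$ on $X(A)$ with $\alpha(h)\in(M_j)_S$ for $h\in\operatorname{Hom}(A,M_j)$. It is an *evaluation* if it has the form $h\mapsto h(a)$ with $a\in A_S$. We define $k$-locality as before.

**Lemma 4.1.** *Let $2\le k\le\infty$.*

(a) *If every continuous $k$-local section on every network is an evaluation, then $M_T$ is $k$-dualizable.*

(b) *Let $A$ be a network with a homomorphism to each $M_j$. If $A$ has a continuous $(k|J|)$-local section that is not an evaluation, then $M_T$ is not $k$-dualizable.*

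*Proof.* (a) Let $\alpha$ be a continuous $k$-local map from the product (2) to $M_T$. We may assume the product is nonempty. By $2$-locality, the $(j,S)$-component of $\alpha((h_i)_{i\in J})$ depends only on $h_j$.

For fixed $S$, these components form a continuous section $\alpha_S$. It is $k$-local, because any $k$ points of $X(A)$ occur as components of $k$ points of the product. So $\alpha_S$ is evaluation at some $a_S$, and $\alpha$ is evaluation at $(a_S)_S\in A^\flat$.

(b) Use the given section in its sort, and fixed evaluations in the other sorts. This defines a continuous map from (2) to $M_T$. It is $k$-local, because $k$ points of the product have at most $k|J|$ components. It is not an evaluation, because every point of $X(A)$ is a component of a point of the product.

Finally, replace $A^\flat$ by its natural image in $M_T^{\operatorname{Hom}(A^\flat,M_T)}$. This image lies in $\mathsf{ISP}(M_T)$, and it has the same space of homomorphisms to $M_T$ and the same evaluations. ∎

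The next lemma shows that only the image of $\delta$ can obstruct a duality.

**Lemma 4.2.** *Let $L\ge2$, and let $\alpha$ be a continuous $(L+1)$-local section of sort $S$ on a network $A$. If $\alpha$ is not an evaluation, then $S=Q$, and on each set of at most $L$ points $\alpha$ agrees with evaluation at an element of $\delta(A_P)$.*

*Proof.* Suppose first that $S=P$. Let $X'$ be the compact space $\bigsqcup_{\lambda\in\Lambda}\operatorname{Hom}(A,M_\lambda)\times\{1,2\}$. The sets
$$\hat p=\{(h,i):h(p)_i=1\},\qquad p\in A_P,$$
form a Boolean algebra of clopen subsets of $X'$. The set $U=\{(h,i):\alpha(h)_i=1\}$ is also clopen.

By $2$-locality, for $x\in U$ and $y\notin U$ some $\hat p$ contains $x$ and omits $y$. By compactness of $X'\setminus U$, and then of $U$, the set $U$ is a finite union of finite intersections of such sets. Hence $U=\hat p$ for some $p$. Since $(M_*)_P$ has one element, $\alpha$ is evaluation at $p$.

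Now suppose $S\ne P$, and let $R\subseteq A_S$ be the corresponding set in (1). For $W\subseteq R$, let $h_W:A\to M_*$ be given by $W$ in sort $S$ and the empty set in the other sorts. Let $\mu(W)$ be the last coordinate of $\alpha(h_W)$. The function $\mu$ is continuous on $\{0,1\}^R$, and $3$-locality gives
$$\mu(\varnothing)=0,\qquad \mu(W\cup W')=\max(\mu(W),\mu(W')).$$

Suppose $\mu(R)=1$. By continuity $\mu(R_0)=1$ for some finite $R_0\subseteq R$, so $\mu(\{a\})=1$ for some $a\in R$. For any $h\in X(A)$, choose $b\in A_S$ whose evaluation agrees with $\alpha$ at $h_{\{a\}}$ and at $h$. Agreement at $h_{\{a\}}$ forces $b=a$. So $\alpha$ is evaluation at $a$.

Suppose instead that $\mu(R)=0$. Then every element whose evaluation agrees with $\alpha$ at $h_R$ lies outside $R$. This forces $S=Q$, and such an element lies in $\delta(A_P)$. Adding $h_R$ to any set of at most $L$ points gives the conclusion. ∎

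## 5. Homomorphisms as edges of a graph

For a network $A$, define a directed multigraph $G(A)$, with loops allowed. Its vertices are the Boolean homomorphisms $u:A_P\to\{0,1\}$. Each $h\in\operatorname{Hom}(A,M_\lambda)$, with $\lambda\in\Lambda$, is an edge of colour $\lambda$. It goes from $u$ to $v$, where $h(p)=(u(p),v(p))$ for $p\in A_P$. For this edge,
$$h(\delta p)=u(p)+v(p).\tag{3}$$

Define an equivalence relation on the vertices by
$$u\sim v\iff u(p)+u(p')=v(p)+v(p')\ \text{ whenever }\delta p=\delta p'.$$

A *route* of $A$, of *length* $r\ge1$, is a sequence $\gamma=(e_1,\dots,e_r)$ in $A_E$, with repetitions allowed, such that
$$\mathrm{src}(e_1)\in\mathrm{in}(A_I),\qquad \mathrm{tgt}(e_i)=\mathrm{src}(e_{i+1})\ \ (i<r),\qquad \mathrm{tgt}(e_r)\in\mathrm{out}(A_O).$$
A vertex $u$ of $G(A)$ assigns to $\gamma$ the binary word $u_\gamma=u(\ell e_1)\cdots u(\ell e_r)$.

**Lemma 5.1.** *There is an edge of colour $\lambda$ from $u$ to $v$ if and only if $u\sim v$ and $(u_\gamma,v_\gamma)\in\rho_\lambda$ for every route $\gamma$.*

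*Proof.* We must extend $(u,v):A_P\to\{0,1\}^2$ to the other sorts.

In sort $Q$, the only requirement is (3). This is well defined on $\delta(A_P)$ exactly when $u\sim v$. The other values in sort $Q$ are arbitrary.

In sorts $E,I,O$, an extension is determined by its values in sort $V$. So we need sets $H_a\subseteq K$, for $a\in A_V$, such that

- $q_0\in H_a$ for all $a\in\mathrm{in}(A_I)$;
- $H_{\mathrm{src}(e)}\cdot(u(\ell e),v(\ell e))\subseteq H_{\mathrm{tgt}(e)}$ for all $e\in A_E$;
- $H_a\subseteq K_{\rm acc}$ for all $a\in\mathrm{out}(A_O)$.

The first two conditions have a least solution. In it, $H_a$ is the set of states reached from $q_0$ by reading the letters along a directed walk in $(A_V,A_E)$, possibly empty, from $\mathrm{in}(A_I)$ to $a$.

All three conditions can be met exactly when this least solution meets the third. Since the empty word is accepted, this says that $(u_\gamma,v_\gamma)\in\rho_\lambda$ for every route $\gamma$. ∎

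A *walk* in $G(A)$ may traverse edges in either direction. It records the edges used and the directions of traversal. Given a weighting of the edges by $\{0,1\}$, a closed walk is *odd* if its weights sum to $1$.

The following is the key lemma.

**Lemma 5.2.** *Weight the edges of $G(A)$ arbitrarily. Suppose that a shortest odd closed walk exists and has length $r\ge5$. Then there is $z\in Z$ such that*

(i) *$r=3^{|z|}$, and $A$ has a route of length $m|z|$;*

(ii) *every route of $A$ has length $m|y|$ for some prefix $y$ of $z$ with $y\in Z$.*

*Proof.* Let $u^i$, for $i\in\mathbb Z/r$, be the successive vertices of the walk. They are distinct, since a repeated vertex would split the walk into two shorter closed walks, one of them odd.

There are also no chords: an edge joins $u^i$ and $u^j$ only if $j-i\in\{0,\pm1\}$. A chord would give two shorter closed walks, each using the chord once, and again one of them would be odd.

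Call vertices $u,v$ *twins* if $u\sim v$ and $u_\gamma=v_\gamma$ for all routes $\gamma$. By Lemma 5.1, twins have the same neighbours. So if $u^i$ and $u^j$ are twins, then $u^j$ is adjacent to both $u^{i-1}$ and $u^{i+1}$. As $r\ge5$, this gives
$$j\in\{i-2,i-1,i\}\cap\{i,i+1,i+2\}=\{i\}.$$
Hence distinct vertices of the walk are never twins. They are, however, all $\sim$-equivalent, by Lemma 5.1.

Suppose both edges of the walk at $u^i$ point away from $u^i$. Then $u^{i-1}_\gamma=\sigma(u^i_\gamma)=u^{i+1}_\gamma$ for every route $\gamma$. So $u^{i-1}$ and $u^{i+1}$ are twins, which is impossible. Each of the $r$ vertices is therefore the tail of at most one of the $r$ edges, and hence of exactly one. After reversing the walk if necessary, its edges are $u^i\to u^{i+1}$.

Thus, for every route $\gamma$ and every $i\ge0$, the word $u^i_\gamma$ is the configuration $\sigma^i(u^0_\gamma)$, and it admits the colour of the edge $u^i\to u^{i+1}$ of the walk. In particular $\sigma^r(u^0_\gamma)=u^0_\gamma$. By Lemma 3.1, the input $z_\gamma$ of $u^0_\gamma$ lies in $Z$, and $3^{|z_\gamma|}$ divides $r$. The route $\gamma$ has length $m|z_\gamma|$.

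There is at least one route, since otherwise $u^0$ and $u^1$ would be twins. The lengths $|z_\gamma|$ are bounded, so let $z$ be a longest word among the $z_\gamma$. By Lemma 3.2, every $z_\gamma$ is a prefix of $z$. This proves (ii).

Every period $3^{|z_\gamma|}$ divides $3^{|z|}$, so $u^0$ and $u^{3^{|z|}}$ are twins. Hence $r$ divides $3^{|z|}$. Since $3^{|z|}$ also divides $r$, this proves (i). ∎

Call a network $C$ *$L$-short* if every weighting of $G(C)$ that has an odd closed walk has one of length at most $L$.

**Lemma 5.3.** *Let $L\ge2$, and let $C_0$ be a finite subnetwork of $A$. Suppose every finite network $C$ with $C_0\le C\le A$ is $L$-short. Then every continuous $(L+1)$-local section $\alpha$ on $A$ is an evaluation.*

*Proof.* By Lemma 4.2, we may assume that $\alpha$ has sort $Q$, and that on any $L$ points it agrees with evaluation at some $\delta p$. Then $\alpha$ vanishes on $\operatorname{Hom}(A,M_*)$. Also, when $G(A)$ is weighted by $\alpha$, it has no odd closed walk of length at most $L$, because the values (3) sum to zero around a closed walk.

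By continuity, there are a finite network $B$ with $C_0\le B\le A$ and a function $\beta:X(B)\to\{0,1\}$ such that $\alpha(h)=\beta(h|_B)$ for all $h\in X(A)$.

For each finite $C$ with $B\le C\le A$, give each edge $h$ of $G(C)$ the weight $\beta(h|_B)$. Let $\Omega(C)$ be the finite set of odd closed walks of length at most $L$ in $G(C)$.

Restriction of homomorphisms sends walks to walks and preserves lengths and weights. So the sets $\Omega(C)$ form an inverse system. An element of its limit would be an odd closed walk of length at most $L$ in $G(A)$. Hence $\Omega(C)=\varnothing$ for some $C$. Since $C$ is $L$-short, $G(C)$ has no odd closed walk at all.

Choose a base vertex in each component of $G(C)$, and let $\varphi(u)$ be the weight of any walk from the base vertex to $u$. This is well defined, and every edge $u\to v$ has weight $\varphi(u)+\varphi(v)$.

Since $C_P$ is a finite Boolean algebra, there is $p\in C_P$ with $\varphi(u)=u(p)$ for all vertices $u$ of $G(C)$. By (3), every edge $h$ of $G(A)$ satisfies
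$$\alpha(h)=\beta(h|_B)=h(\delta p).$$
On $\operatorname{Hom}(A,M_*)$, both $\alpha(h)$ and $h(\delta p)$ are zero. So $\alpha$ is evaluation at $\delta p$. ∎

## 6. Proof of Theorem B

### Sufficiency

Suppose $Z$ is finite. By Lemma 5.2, every network is $L$-short for
$$L=\max\bigl(\{4\}\cup\{3^{|z|}:z\in Z\}\bigr).$$
By Lemmas 5.3 and 4.1(a), $M_T$ is $(L+1)$-dualizable. If $Z$ is empty, then $L=4$. This proves part 3 and the "if" direction of part 2.

Now suppose only that $Z$ has no infinite prefix chain. We show that every network $A$ satisfies the hypothesis of Lemma 5.3, with $L$ and $C_0$ depending on $A$. Let
$$N=\{n\ge1: A\text{ has a route of length }mn\}.$$

*Case 1: $N$ is finite.* Routes of subnetworks are routes of $A$. By Lemma 5.2(i), every subnetwork of $A$ is $L$-short for $L=\max(\{4\}\cup\{3^n:n\in N\})$.

*Case 2: $N$ is infinite.* Let $U_n$ be the set of infinite words in $\Delta^\omega$ whose prefix of length $n$ lies in $Z$. These sets are closed, and $\bigcap_{n\in N}U_n$ is empty because $Z$ has no infinite chain. By compactness, $\bigcap_{n\in N_0}U_n$ is empty for some finite $N_0\subseteq N$.

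Choose a finite subnetwork $C_0\le A$ that has a route of length $mn$ for each $n\in N_0$. Suppose some $C$ with $C_0\le C\le A$ is not $4$-short. Then Lemma 5.2(ii) gives a word $z$ that has a prefix in $Z$ of each length $n\in N_0$. Any infinite extension of $z$ lies in $\bigcap_{n\in N_0}U_n$, a contradiction. So we can take $L=4$.

In both cases, Lemma 5.3 shows that every continuous local section on $A$ is an evaluation. By Lemma 4.1(a), $M_T$ is dualizable.

### Necessity

Let $Z_0\subseteq Z$ be a nonempty prefix chain, and put
$$Y=\varprojlim_{z\in Z_0}\mathbb Z/3^{|z|}.$$
This is a finite cyclic group if $Z_0$ is finite, and the group of $3$-adic integers otherwise. For $u\in Y$, write $c_z(u)$ for $c_z(u\bmod 3^{|z|})$. Define a network $A$ as follows.

- $(A_V,A_E,\mathrm{src},\mathrm{tgt})$ is a disjoint union of directed paths $\gamma_z$, for $z\in Z_0$, where $\gamma_z$ has $m|z|$ edges.
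- $A_I=A_O=Z_0$. The elements $\mathrm{in}(z)$ and $\mathrm{out}(z)$ are the first and last vertices of $\gamma_z$.
- $A_P$ is the Boolean algebra of continuous functions $Y\to\{0,1\}$.
- If $e$ is the $i$th edge of $\gamma_z$, then $(\ell e)(u)$ is the $i$th bit of $c_z(u)$.
- $A_Q$ is obtained from $A_P$ by identifying each $p$ with $\neg p$, and $\delta$ is the quotient map.

By Stone duality, the vertices of $G(A)$ are the points of $Y$. They are all $\sim$-equivalent. The routes are exactly the paths $\gamma_z$, and $u_{\gamma_z}=c_z(u)$. By Lemmas 3.1 and 5.1, there is an edge $u\to v$ of colour $\lambda$ exactly when $v=u+1$ and $c_z(u)$ admits $\lambda$ for every $z\in Z_0$.

For $u=0$, every colour qualifies. So $A$ has a homomorphism to every $M_\lambda$. It also has one to $M_*$.

For $u\ne0$, let $\nu$ be the position of its first nonzero ternary digit $u_\nu$. The words $z\in Z_0$ with $|z|>\nu$ share the same letter $z_\nu$, because $Z_0$ is a chain. For these words, $c_z(u)$ admits $(z_\nu,u_\nu)$. For the other words, $c_z(u)$ has clock $0$ and admits every colour. Hence there is an edge $u\to u+1$ for every $u\in Y$.

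Define a continuous section $\alpha$ of sort $Q$ by
$$\alpha=1\text{ on each }\operatorname{Hom}(A,M_\lambda),\qquad \alpha=0\text{ on }\operatorname{Hom}(A,M_*).$$

*The section $\alpha$ is not an evaluation.* The map $\delta$ is onto. If $\alpha$ were evaluation at $\delta p$, then (3) would give $p(u+1)=p(u)+1$ for all $u\in Y$. But $p$ is continuous, so it has period $3^n$ for some $n$. As $3^n$ is odd, this is impossible.

*The section $\alpha$ is $k$-local whenever $k<3^{|z|}$ for some $z\in Z_0$.* Given at most $k$ points of $X(A)$, choose a residue $a$ modulo $3^{|z|}$ that is not the residue of the tail of any edge among them. Let $p(u)$ be the parity of the least nonnegative residue of $u-a-1$ modulo $3^{|z|}$. Then $p(u)+p(u+1)=1$ whenever $u\not\equiv a$. So evaluation at $\delta p$ agrees with $\alpha$ on the given points.

If $Z$ contains an infinite chain, take it as $Z_0$. Then $\alpha$ is local, and Lemma 4.1(b) shows that $M_T$ is not dualizable.

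If $Z$ is infinite and $2\le k<\infty$, take $Z_0=\{z\}$ with $3^{|z|}>k|J|$. Lemma 4.1(b) shows that $M_T$ is not $k$-dualizable. So $M_T$ is not finitely dualizable. This completes the proof of Theorem B. ∎

## 7. Proof of Theorem A

Proposition 2.2 gives the upper bounds. For the lower bounds we use three classical facts [17]:

- non-halting is $\Pi^0_1$-complete;
- finiteness of a computably enumerable (c.e.) set is $\Sigma^0_2$-complete;
- well-foundedness of a c.e. subtree of $\mathbb N^{<\omega}$ is $\Pi^1_1$-complete.

**Simulating Turing machines.** Take a deterministic one-tape Turing machine that can sense the ends of its input. We can compute a machine $T$ such that $Z(T)$ consists of the nonempty inputs $z$ accepted within $3^{|z|}-2$ steps without leaving the input cells.

This is the usual simulation. The first application of $\Phi$ marks the end cells and places the head on the left one. Each further application performs one step. When the machine accepts, the head's cell becomes $\mathsf{acc}$ permanently. A head that leaves the input disappears.

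**Padding.** Let $W$ be a c.e. set of words over $\{0,1,\#\}$, none ending in $0$. From an index for $W$ we can compute a machine $T_W$ such that

- every word of $Z(T_W)$ has the form $w0^b\#$ with $w\in W$ and $b\ge0$;
- for each $w\in W$, the word $w0^b\#$ lies in $Z(T_W)$ for all sufficiently large $b$.

The underlying Turing machine checks for the final $\#$ and erases it, together with the block of zeros before it. It then returns to the left end and runs a semi-decision procedure for $W$ designed for a right-infinite tape. For fixed $w\in W$, this procedure needs a fixed amount of space, and the total time is $O(b)$. Both bounds are therefore met when $b$ is large.

**Part 1.** Given a c.e. tree $\mathcal T\subseteq\mathbb N^{<\omega}$, let $W$ consist of all words
$$1^{a_1}0^{b_1}\#\cdots1^{a_{r-1}}0^{b_{r-1}}\#\,1^{a_r}$$
with $r\ge1$, $(a_1,\dots,a_r)\in\mathcal T$ and arbitrary $b_i\ge0$.

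Each word of $Z(T_W)$ ends in $\#$ and codes a node of $\mathcal T$. If one such word is a proper prefix of another, its node is a proper initial segment of the other's node. So an infinite chain in $Z(T_W)$ gives an infinite branch of $\mathcal T$.

Conversely, given an infinite branch $(a_1,a_2,\dots)$, choose $b_1,b_2,\dots$ successively, each sufficiently large. The words $1^{a_1}0^{b_1}\#\cdots1^{a_r}0^{b_r}\#$ then form an infinite chain in $Z(T_W)$.

By Theorem B, $M_{T_W}$ is dualizable if and only if $\mathcal T$ is well-founded.

**Part 2.** Given a c.e. set, take a one-tape enumerator that enters a designated state once for each new element. Consider the Turing machine that, on input $1^n$, simulates $n$ steps of the enumerator and accepts if the enumerator is then in the designated state. With a suitable tape alphabet it runs within the input cells, in time polynomial in $n$.

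For the associated machine $T$, the language $Z(T)$ therefore differs from the accepted language by finitely many words. By Theorem B, $M_T$ is finitely dualizable if and only if the given set is finite.

**Part 3.** Given a program, let $W$ be empty if it never halts, and let $W$ be the set of all words not ending in $0$ if it halts. This set is c.e., uniformly in the program.

In the first case $Z(T_W)$ is empty, so $M_{T_W}$ is $5$-dualizable, and hence $k$-dualizable for all $k\ge5$. In the second case $Z(T_W)$ contains an infinite chain $0^{b_1}\#,\ 0^{b_1}\#0^{b_2}\#,\ \dots$, so $M_{T_W}$ is not dualizable. Both assertions of part 3 follow.

**Part 4.** Let $T$ simulate a Turing machine that recognizes $\{1^n\#:n\ge0\}$ in one pass. Then $Z(T)$ is an infinite antichain in the prefix order. By Theorem B, $M_T$ is dualizable but not finitely dualizable. ∎

Applying the reduction in part 3 to a program that searches for a contradiction in ZFC gives the following.

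**Corollary.** *One can compute the operation tables of a finite algebra that is dualizable if and only if ZFC is consistent.*
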